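\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\dem}{{\it Proof.\/ }}
\newcommand{\eck}{\nolinebreak\hspace{\fill}\rule{.9ex}{1ex}\medskip}
\newcommand{\rem}{\medskip\refstepcounter{thm}{\bf Remark \thethm\hskip1ex}}
\newcommand{\quest}{\medskip\refstepcounter{thm}{\bf Question \thethm\hskip1ex}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\title{Lacunary sets and meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\parindent0pt
\parskip3pt
\maketitle

\begin{abstract}
\noindent
We study converses to the density condition for Rudin's $\Lambda(q)$ sets. We show that the $\Lambda(2s)$ constant of a finite set is attained, up to a factor $6$, on a subset whose Freiman dimension is polylogarithmic in its size. For sets of monomials with bounded partial degrees, it follows that counting elements in meshes determines the exponent of growth of the $\Lambda(q)$ constants. A second argument yields the same conclusion in every abelian group when the mesh exponent is less than $2$. Consequently, a $p$-Sidon set is a $\Lambda(q)$ set for all $q$ whenever $p<4/3$, and for every $p<2$ in the first setting. We also obtain dimension free $L^q$ bounds on flat tori.
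\end{abstract}

\section{Introduction}

This article deals with the following question on a set $E$ of characters.
\begin{itemize}
\item[$(\dagger)$] Suppose that, for any $d$ characters $\lambda_1,\dots,\lambda_d$, only polynomially many of the $3^d$ sums $\sum\eps_i\lambda_i$ with $\eps_i\in\{-1,0,1\}$ belong to $E$. Are the $L^q$ and $L^2$ norms equivalent on the polynomials with spectrum in $E$?
\end{itemize}

Rudin gave a sufficient condition for $\Lambda(q)$ sets that counts representations \cite[Th.~4.5]{ru60} and a necessary condition that bounds their density \cite[Th.~3.5]{ru60}. Harcharras, Neuwirth and Oleszkiewicz \cite{hno} carried both over to sets of matrix entries, in order to find out how sparse a matrix must be for its Schatten norm to be insensitive to signs. Already for characters, the counting condition is far from necessary (see \cite{ll}), and it has not been known whether a strong density condition suffices. This is Question $(\dagger)$, and we stay with characters throughout.

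The question contains a classical one. Sidon sets are $\Lambda(q)$ sets with constant $O(q^{1/2})$ \cite{ru60}, and Pisier proved the converse (see \cite{pi83}). The $p$-Sidon sets of \cite{bp72,er74} satisfy the hypothesis of $(\dagger)$ for all $p<2$. To our knowledge it has remained open whether they are $\Lambda(q)$ sets for even one $q$; see \cite{bl01} for this circle of problems. They share some arithmetic properties with $\Lambda(1)$ sets \cite{fp83}. Rodr\'\i guez-Piazza \cite{ro87} characterized their almost sure counterpart by a density condition, and for $p<4/3$ this condition implies the $p_1$-Sidon property for some $p_1<2$ \cite{lr03}. The closest results on $\Lambda(q)$ constants are Bonami's inequality \cite{bo70} and Blei's theory of combinatorial dimension \cite{bl84}. They concern products of a \emph{bounded} number of independent characters.

We answer $(\dagger)$ affirmatively, with the optimal exponent for the constants, in two situations (Th.~\ref{main}). The first is that of arbitrary sets of monomials with bounded partial degrees, such as multilinear monomials of unbounded total degree. It rests on a structure theorem that is valid in every abelian group (Th.~\ref{dim}): a large $\Lambda(2s)$ constant always comes from a subset of very small dimension. The second is that of an arbitrary group, $\Z$ included, when the polynomial in $(\dagger)$ has degree less than $2$. We do not settle $(\dagger)$ for sets of integers and higher degrees, nor its matrix counterpart; these questions are stated at the end.

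\medskip
{\bf Terminology } $\Gamma$ is a discrete abelian group, written additively. The \emph{mesh} generated by $\lambda_1,\dots,\lambda_d\in\Gamma$ is the set of sums $\sum\eps_i\lambda_i$ with $\eps_i\in\{-1,0,1\}$. A finite set is \emph{quasi-independent} if no nontrivial sum of this kind of its elements vanishes. Every finite set lies in the mesh generated by any of its maximal quasi-independent subsets. $\Z^{(\N)}$ is the group of finitely supported integer sequences, the dual of the infinite torus. A subset of $\Z^{(\N)}$ has \emph{bounded partial degrees} if the coordinates of its elements are uniformly bounded.

\medskip
{\bf Notation } Integrals and $L^q$ norms refer to the normalized Haar measure on the dual of $\Gamma$, and $\e_y$ is the character given by $y\in\Gamma$. For a finitely supported family $a=(a_y)$ we set $f_a=\sum a_y\e_y$. We write $H$ for Shannon's entropy and $I$ for mutual information. Logarithms are natural and $u_+=\max(u,0)$. The letter $s$ denotes an integer $s\ge2$.

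\section{Definitions and main results}

\begin{dfn}
Let $E\subseteq\Gamma$.

$(a)$ For $q>2$, let $K_q(E)$ be the supremum of $\|f_a\|_q/\|a\|_2$ over the nonzero $a$ with finite support in $E$. Then $E$ is a $\Lambda(q)$ set if $K_q(E)<\infty$.

$(b)$ For $1\le p<2$, $E$ is a $p$-Sidon set if $\|a\|_p\le C\|f_a\|_\infty$ for a constant $C$ and all such $a$.

$(c)$ For $d\ge1$, let $\varphi_E(d)$ be the largest number of elements of $E$ in a mesh with at most $d$ generators. The mesh exponent and the $\Lambda$ exponent of $E$ are
$$
\kappa(E)=\limsup_{d\to\infty}\frac{\log\varphi_E(d)}{\log d},\qquad
\delta(E)=\limsup_{q\to\infty}\frac{2\log K_q(E)}{\log q}.
$$
\end{dfn}
Note that $K_q(E)$ increases with $q$, that $K_q(E)^2\le\#E$, and that $\kappa(E)\ge1$ if $E$ is infinite. If $\delta(E)<\infty$, then $E$ is a $\Lambda(q)$ set for all $q$.

\begin{thm}\label{main}
Let $E\subseteq\Gamma$ be infinite. Then $\kappa(E)=\delta(E)$ in each of the following cases:

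$(a)$ $\Gamma=\Z^{(\N)}$ and $E$ has bounded partial degrees;

$(b)$ $\Gamma$ is arbitrary and $\kappa(E)<2$.

In case $(a)$, $E$ is a $\Lambda(q)$ set for all $q$ as soon as $\log\varphi_E(d)=O(d^\eta)$ for some $\eta<1/5$.
\end{thm}

\begin{cor}\label{sidon}
Let $E$ be a $p$-Sidon set. Suppose that $p<4/3$, or that $p<2$ and $E\subseteq\Z^{(\N)}$ has bounded partial degrees. Then $E$ is a $\Lambda(q)$ set for all $q$, and
$$
K_q(E)\le q^{\,p/(4-2p)+o(1)}\qquad(q\to\infty).
$$
\end{cor}
The exponent is optimal. For instance, the sums of $k$ distinct basis vectors of $\Z^{(\N)}$ form a $2k/(k+1)$-Sidon set by the Bohnenblust--Hille inequality, and their mesh exponent is $k$. Blei's fractional Cartesian products provide the intermediate values of $p$ \cite{bl01}.

The structure theorem involves the following notion.

\begin{dfn}
Let $B\subseteq\Gamma$ be finite and nonempty. A relation in $B$ is a sequence $(y_1,\dots,y_{2s})\in B^{2s}$ such that $y_1+\dots+y_s=y_{s+1}+\dots+y_{2s}$. Let $\mathcal F_s(B)$ be the space of the functions $\omega\colon B\to\R$ such that
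$$
\omega(y_1)+\dots+\omega(y_s)=\omega(y_{s+1})+\dots+\omega(y_{2s})
$$
for every relation in $B$, and set $d_s(B)=\dim\mathcal F_s(B)$.
\end{dfn}
Thus $d_s(B)-1$ is the Freiman dimension of order $s$. If $\Gamma$ lies in a real vector space, linear forms restrict to elements of $\mathcal F_s(B)$, so that the span of $B$ has dimension at most $d_s(B)$.

\begin{thm}\label{dim}
Every finite nonempty set $E\subseteq\Gamma$ has a nonempty subset $B$ such that
$$
K_{2s}(E)\le6K_{2s}(B)\le6(\#B)^{1/2}
\qquad\text{and}\qquad
d_s(B)\le1000\,s\log^5(e\,\#B).
$$
\end{thm}

\section{$\Lambda(q)$ sets as sets of large dimension}

We prove Th.~\ref{dim} by studying a polynomial that is extremal when the coefficients are measured in $\ell^r$, with $r$ slightly less than $2$. Trading a summable loss for a small gain imitates the extraction of sublinear expanders by Koml\'os and Szemer\'edi \cite{ks96}. The iteration in Lemma~\ref{tail} is modelled on Herbst's argument (see \cite{le01}).

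\begin{lem}\label{extremal}
Let $E$ be finite and nonempty, $0<\eps\le1$ and $r=2-\eps$. There are a set $B\subseteq E$, a probability $\mu$ with support $B$ and a random relation $(Y_1,\dots,Y_{2s})$ in $B$ such that

$(i)$ $K_{2s}(E)\le(\#E)^{\eps/2}K_{2s}(B)$;

$(ii)$ each $Y_i$ has law $\mu$;

$(iii)$ $\E\prod_{i=1}^{2s}w_i(Y_i)\le\prod_{i=1}^{2s}\|w_i\|_{L^r(\mu)}$ for all functions $w_i\colon B\to[0,\infty)$.
\end{lem}
\dem
Let $M$ be the maximum of $\|f_a\|_{2s}$ over the $a$ supported by $E$ with $\|a\|_r=1$. We have
$$
\|f_a\|_{2s}^{2s}=\sum_{\text{relations}}a_{y_1}\cdots a_{y_s}\overline{a_{y_{s+1}}\cdots a_{y_{2s}}},
$$
so the maximum is attained at some $a\ge0$. Let $B$ be its support and $\mu(y)=a_y^r$. Choose the relation $(y_1,\dots,y_{2s})$ with probability $M^{-2s}\prod a_{y_i}$.

$(i)$ Every $b$ supported by $E$ satisfies $\|b\|_2\le\|b\|_r\le(\#E)^{\eps/2}\|b\|_2$. Hence $K_{2s}(E)\le(\#E)^{\eps/2}M$ and $M\le K_{2s}(B)$.

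$(ii)$ The derivative of $2s\log(\|f_a\|_{2s}/\|a\|_r)$ with respect to $\log a_y$ vanishes for $y\in B$. This reads $\sum_i\mathbb P[Y_i=y]=2s\mu(y)$. The $Y_i$ have a common law, because one may permute the terms of each half of a relation and exchange the two halves.

$(iii)$ Let $g_i=f_{aw_i}$. By H\"older's inequality and the definition of $M$,
$$
M^{2s}\,\E\prod w_i(Y_i)=\int g_1\cdots g_s\overline{g_{s+1}\cdots g_{2s}}
\le\prod\|g_i\|_{2s}\le M^{2s}\prod\|aw_i\|_r,
$$
and $\|aw_i\|_r=\|w_i\|_{L^r(\mu)}$.\eck

The next lemma shows that the elements of $\mathcal F_s(B)$ have exponential tails for $\mu$. The reason is that a large value of $\omega$ in a relation must be compensated by other terms, so that it counts twice on the left of $(iii)$, against only $r$ times on the right.

\begin{lem}\label{tail}
In the situation of Lemma~\ref{extremal}, let $\omega\in\mathcal F_s(B)$ with $\int\omega^2\,d\mu\le1$. Then
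$$
|\omega(y)|\le11\sqrt s\,\eps^{-1}\log\bigl(e/\mu(y)\bigr)\qquad\text{for all }y\in B.
$$
\end{lem}
\dem
Set $\rho=r/2=1-\eps/2$, $\tau_0=\eps/(10\sqrt s)$ and
$$
T(\tau)=\int\bigl(e^{\tau(|\omega|-\sqrt s)_+}-1\bigr)\,d\mu.
$$
The function $T$ is convex and increasing, and $T(0)=0$. We shall show that $sT(\tau_0)\le\eps/4$.

$(a)$ Let $0<\tau\le\tau_0$ and $w(u)=\exp\bigl(\tau(u-\sqrt s)_+-\tau u/2\bigr)$. Put $u_i=\omega(Y_i)$ for $i\le s$ and $u_i=-\omega(Y_i)$ for $i>s$. As $\sum u_i=0$,
$$
\prod_iw(u_i)=\prod_ie^{\tau(u_i-\sqrt s)_+}\ge1+\sum_i\bigl(e^{\tau(u_i-\sqrt s)_+}-1\bigr).
$$
By $(ii)$, the right side has expectation $1+sT(\tau)$. By $(iii)$ and the Arithmetic-Geometric Mean Inequality,
\begin{equation}\label{test}
1+sT(\tau)\le\Bigl(\int\frac{w(\omega)^r+w(-\omega)^r}2\,d\mu\Bigr)^{s/\rho}.
\end{equation}
The integrand equals $e^{\rho\tau(|\omega|-\sqrt s)_+}\cosh\bigl(\rho\tau\min(|\omega|,\sqrt s)\bigr)$. Since $\cosh v\le1+v^2$ for $|v|\le1$, the integral is at most $1+\tau^2+(1+s\tau^2)T(\rho\tau)$. Take logarithms in \eqref{test} and use $x/(1+x)\le\log(1+x)\le x$. We get
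\begin{equation}\label{step}
\frac{T(\tau)}\tau\le\bigl(1+sT(\tau)\bigr)(1+s\tau^2)
\Bigl(\frac{T(\rho\tau)}{\rho\tau}+\frac\tau\rho\Bigr).
\end{equation}

$(b)$ We iterate \eqref{step} along $\tau,\rho\tau,\rho^2\tau,\dots$ We have $T(\rho^j\tau)\le\rho^jT(\tau)$, $\sum_j\rho^j=2/\eps$, $\rho\ge1/2$ and
$$
\lim_{t\to0}\frac{T(t)}t=\int(|\omega|-\sqrt s)_+\,d\mu\le\frac1{4\sqrt s}.
$$
Therefore
$$
sT(\tau)\le\exp\Bigl(\frac2\eps\bigl(sT(\tau)+s\tau^2\bigr)\Bigr)
\Bigl(\frac{\tau\sqrt s}4+\frac{4s\tau^2}\eps\Bigr).
$$
If $sT(\tau)=\eps/4$ for some $\tau\le\tau_0$, the right side is at most $e^{0.52}(\eps/40+\eps/25)<\eps/4$, a contradiction. By continuity, $sT(\tau_0)\le\eps/4$.

In particular $T(\tau_0)\le1$, so that $|\omega(y)|\le\sqrt s+\tau_0^{-1}\log(1+1/\mu(y))$. The lemma follows.\eck

{\it Proof of Theorem \ref{dim}.\/ }
In the situation of Lemma~\ref{extremal}, let $(\omega_j)$ be an orthonormal basis of $\mathcal F_s(B)$ in $L^2(\mu)$. Then $\sum_j\omega_j(y)^2$ is the maximum of $\omega(y)^2$ over the unit ball of $\mathcal F_s(B)$. By Lemma~\ref{tail} and the concavity of $\log^2$ on $[e,\infty)$,
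\begin{equation}\label{trace}
d_s(B)=\sum_{y\in B}\mu(y)\sum_j\omega_j(y)^2
\le121\,s\eps^{-2}\log^2(e\,\#B).
\end{equation}
Now let $E_0=E$. Given $E_j$, set $\ell_j=\log(e\,\#E_j)$ and let $E_{j+1}$ be the subset of $E_j$ provided by Lemma~\ref{extremal} for $\eps=\ell_j^{-3/2}$. Then $K_{2s}(E_j)\le\exp(\ell_j^{-1/2}/2)K_{2s}(E_{j+1})$. As all $\ell_j\ge1$, there is a first index $m$ with $\ell_{m+1}\ge\ell_m/2$. Let $B=E_{m+1}$. By \eqref{trace},
$$
d_s(B)\le121\,s\,\ell_m^3\ell_{m+1}^2\le968\,s\,\ell_{m+1}^5.
$$
Furthermore $\ell_j\ge2^{m-j}$ for $j\le m$, so the losses multiply to at most $\exp\bigl(\frac12\sum_{i\ge0}2^{-i/2}\bigr)<6$.\eck

\begin{cor}
Let $E$ be a subset of a real vector space and $\eta<1/5$. If each subspace of finite dimension $d$ contains at most $A\exp(Ad^\eta)$ elements of $E$, then $E$ is a $\Lambda(q)$ set for all $q$, with constant depending only on $A$, $\eta$ and $q$.
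\end{cor}
\dem
Apply Th.~\ref{dim} to a finite subset of $E$. Then $\ell=\log(e\,\#B)$ satisfies $\ell\le1+\log A+A(1000s\ell^5)^\eta$, which bounds $\ell$.\eck

\rem
As $K_4(B)^4\le\#B$, we also get an inverse theorem at the lowest level of additive energy. If a finite set $E\subseteq\R^n$ has $K(\#E)^2$ solutions to $y_1+y_2=y_3+y_4$, it has a subset $B$ with $\#B\ge K/6^4$ that spans a space of dimension at most $2000\log^5(e\,\#B)$. The weak polynomial Freiman--Ruzsa theorem \cite{ggmt} gives better information when $K$ is close to $\#E$. The present statement already applies when $K$ is a large constant.

\section{The intersection of a $\Lambda(q)$ set with a mesh}

We first recall the classical necessary conditions.

\begin{prp}\label{mesh}
Let $E\subseteq\Gamma$ and let $d\ge1$ be an integer.

$(a)$ $\varphi_E(d)\le(2s+1)^{d/s}K_{2s}(E)^2$. Consequently $\kappa(E)\le\delta(E)$.

$(b)$ If $E$ is a $p$-Sidon set, then $\varphi_E(d)\le C(d\log2d)^{p/(2-p)}$ with $C$ independent of $d$. Consequently $\kappa(E)\le p/(2-p)$.
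\end{prp}
\dem
Let $B$ be the intersection of $E$ with a mesh with $d$ generators.

$(a)$ Let $f=\sum_{y\in B}\e_y$. The coefficients of $f^s$ sum up to $(\#B)^s$ and at most $(2s+1)^d$ of them are nonzero. Hence $\|f\|_{2s}^{2s}\ge(\#B)^{2s}(2s+1)^{-d}$, which yields the inequality. For the consequence, choose $s$ of order $d\log d$.

$(b)$ Any sum $\sum_{y\in B}\pm\e_y$ is obtained by substituting the generators into a trigonometric polynomial in $d$ variables, of degree at most $1$ in each. By the Kahane--Salem--Zygmund inequality \cite[Ch.~6]{ka85}, some choice of signs makes its uniform norm at most $C(\#B\cdot d\log2d)^{1/2}$. It remains to compare this with $(\#B)^{1/p}$.\eck

Corollary~\ref{sidon} follows from Th.~\ref{main} and Prop.~\ref{mesh}$(b)$, since $p/(2-p)<2$ if $p<4/3$.

\medskip
{\it Proof of Theorem \ref{main} in case $(a)$.\/ }
Let the coordinates be bounded by $D$. Apply Th.~\ref{dim} to a finite subset of $E$ and set $\ell=\log(e\,\#B)$ and $d=1000s\ell^5$. The span of $B$ has dimension at most $d$, so it projects injectively on some set of at most $d$ coordinates.

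A quasi-independent subset of $B$ with $n$ elements has $2^n$ distinct subset sums. Hence $2^n\le(2Dn+1)^d$ and $n\le C_Dd\log d$. As $B$ lies in the mesh generated by a maximal such subset,
\begin{equation}\label{self}
e^{\ell-1}=\#B\le\varphi_E(C_Dd\log d).
\end{equation}
Suppose that $\varphi_E(t)\le At^k$ for all $t\ge1$. Then \eqref{self} yields first $\ell\le C\log s$ and then $\#B\le C(s\log^6s)^k$, with constants that depend only on $A$, $k$ and $D$. Thus
$$
K_{2s}(E)\le C'(s\log^6s)^{k/2},
$$
and $\delta(E)\le\kappa(E)$. The reverse inequality is Prop.~\ref{mesh}$(a)$.

If $\log\varphi_E(t)=O(t^\eta)$ with $\eta<1/5$, then \eqref{self} bounds $\ell$ for each $s$, independently of the finite subset. So $K_{2s}(E)<\infty$.\eck

\rem
This applies to sets of integers as follows. Let $n_1\ge1$, $n_{j+1}\ge3n_j$ and $n_{j+1}/n_j\to\infty$, and let $E\subseteq\Z$ consist of finite sums $\sum x_jn_j$ with $x_j\in\{-1,0,1\}$. The set $\tilde E\subseteq\Z^{(\N)}$ of the corresponding digit sequences satisfies $\varphi_{\tilde E}\le\varphi_E$. Given $s$, choose $j_0$ such that $n_{j+1}\ge(2s+2)n_j$ for $j\ge j_0$, and split $E$ according to the first $j_0$ digits. Each of these finitely many pieces has the same relations as its counterpart in $\tilde E$. Hence, for every $p<2$, a $p$-Sidon set in the spectrum of the Riesz product built on $(n_j)$ is a $\Lambda(q)$ set for all $q$.

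\section{Short vectors in lattices}

Let $L$ be a lattice of rank $d\ge1$ whose sublattices all have determinant at least $1$. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{rs24} states that
\begin{equation}\label{rm}
\sum_{y\in L}\exp\bigl(-100\pi(\log d+2)^2|y|^2\bigr)\le\frac32.
\end{equation}
Th.~\ref{dim} turns this count into an inequality between norms that does not involve the rank. For $L=\Z^n$, a bound of this kind follows from hypercontractivity, by way of the product structure.

\begin{thm}
There is an absolute constant $C$ with the following property. Let $L\subseteq\R^n$ be a lattice whose sublattices all have determinant at least $1$, and let $R\ge1$ and $q\ge4$. Every polynomial $f$ on the dual torus whose frequencies $y\in L$ satisfy $|y|\le R$ obeys
$$
\|f\|_q\le\exp\bigl(CR^2\log^2(qR)\bigr)\,\|f\|_2.
$$
\end{thm}
\dem
Apply Th.~\ref{dim} with $s=\lceil q/2\rceil$ to the set of these frequencies, and let $\ell=\log(e\,\#B)$. We may suppose that $B\ne\{0\}$. It generates a sublattice of rank at most $1000s\ell^5$, to which \eqref{rm} applies. Hence $\ell\le C_1R^2(\log s+\log\ell)^2$, and so $\ell\le C_2R^2\log^2(sR)$. Finally, $\|f\|_q\le6e^{\ell/2}\|f\|_2$.\eck

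\section{A random walk on a sparse set}

We turn to case $(b)$ of Th.~\ref{main}, where $\mathcal F_s(B)$ may contain only the constants. We first show that a sum of independent elements of $E$ almost determines its terms. We then confront this with a correlation inequality. The starting point is a form of Chang's lemma \cite{ch02}, close to a result of Shkredov and Yekhanin \cite{sy11}.

\begin{lem}\label{chang}
Let $\alpha,\beta$ be finitely supported probabilities on $\Gamma$ and $\sigma(y)=\sum_u\sqrt{\alpha(u)\beta(u+y)}$. If $Q$ is quasi-independent, then
$$
\sum_{y\in Q}\sigma(y)^2\le6\bigl(1+H(\alpha)+H(\beta)\bigr).
$$
\end{lem}
\dem
Let $g=f_{\sqrt\alpha}$, $h=f_{\sqrt\beta}$, $P=\sum_{y\in Q}\sigma(y)\e_y$ and $v=\sum_{y\in Q}\sigma(y)^2$. Then
$$
v=\int g\bar hP\le\frac12\int(|g|^2+|h|^2)|P|.
$$
Rudin's inequality for quasi-independent sets states that $\int\exp(\re\sum_Qc_y\e_y)\le\exp(\frac12\sum|c_y|^2)$. As $|P|\le\sqrt2\max_{\zeta^4=1}\re\zeta P$, it yields $\int e^{|P|/2}\le4e^{v/4}$.

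Differentiating the Hausdorff--Young inequality at the exponent $2$ gives Hirschman's inequality $\int|g|^2\log|g|^2\le H(\alpha)$. By Gibbs' variational principle,
$$
\frac12\int|g|^2|P|\le\int|g|^2\log|g|^2+\log\int e^{|P|/2}\le H(\alpha)+\log4+\frac v4,
$$
and similarly for $h$. Adding up, $v\le2H(\alpha)+2H(\beta)+4\log4$.\eck

\begin{prp}\label{walk}
Suppose that $\varphi_E(d)\le Ad^k$ for all $d\ge1$, and let $k'>k\ge1$. There is $C_0=C_0(A,k,k')$ such that, for independent copies $Y_1,Y_2,\dots$ of any finitely supported random element of $E\cup(-E)$,
$$
H(Y_1\mid Y_1+\dots+Y_j)\le k'\log j+C_0\qquad\text{for all }j\ge1.
$$
\end{prp}
\dem
Denote the left side by $\gamma_j$. Fix $j$ and let $n=2j-1$. Write $W=Y_1+\dots+Y_n=U+Y+V$, where $Y=Y_j$ and $U$, $V$ are sums of $j-1$ terms each. Let $\alpha_W$ and $\beta_W$ be the laws of $U$ and of $U+Y$ given $W$, let $\sigma_W$ be the function of Lemma~\ref{chang}, and set $L_W=1+H(\alpha_W)+H(\beta_W)$. Each $Y_i$ has entropy $\gamma_n$ given $W$, so that
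\begin{equation}\label{L}
\E L_W\le1+n\gamma_n.
\end{equation}

$(a)$ Let $\pi$ be the law of $U$ given $(W,Y)$. By Jensen's inequality,
\begin{align*}
-\E\log\sigma_W(Y)&\le\E\log\frac{\pi(U)}{\sqrt{\alpha_W(U)\beta_W(U+Y)}}\\
&=\tfrac12I(U;Y\mid W)+\tfrac12I(U+Y;Y\mid W)=\gamma_n-\gamma_j.
\end{align*}
We used that $H(Y\mid U,W)=H(Y\mid Y+V)=\gamma_j$ and $H(Y\mid U+Y,W)=H(Y\mid U+Y)=\gamma_j$. As $0<\sigma_W(Y)\le1$, the number $J=\lceil-\log\sigma_W(Y)\rceil$ is a nonnegative integer, and $\E J\le1+\gamma_n-\gamma_j$. Comparison with a geometric law shows that $H(J)\le1+\E J$.

$(b)$ Given $W$ and $J$, the element $Y$ lies in the set of the $y\in E\cup(-E)$ with $\sigma_W(y)\ge e^{-J}$. By Lemma~\ref{chang}, the quasi-independent subsets of this set have at most $6L_We^{2J}$ elements. Meshes being symmetric, the set itself has at most $2A(6L_We^{2J})^k$ elements. With \eqref{L} we obtain
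\begin{align*}
\gamma_n&\le H(J)+H(Y\mid W,J)\\
&\le(2k+1)(\gamma_n-\gamma_j)+k\log n+k\log(1+\gamma_n)+C.
\end{align*}
Here and below, $C$ depends only on $A$, $k$ and $k'$. Let $b=2k+1$. As $k\log(1+x)\le(1-k/k')x+C$ for $x\ge0$,
\begin{equation}\label{contract}
b\gamma_j\le(b-k/k')\gamma_n+k\log n+C.
\end{equation}

$(c)$ The number $M=\sup_j(\gamma_j-k'\log j)$ is finite because $\gamma_j\le H(Y_1)$. Insert $\gamma_n\le M+k'\log n$ and $n\le2j$ into \eqref{contract}. This gives $b(\gamma_j-k'\log j)\le(b-k/k')M+C$ for all $j$, whence $M\le Ck'/k$.\eck

The correlation inequality is due to Regev and Stephens-Davidowitz \cite{rs17}. We reproduce their short proof, as our lattices need not have full rank.

\begin{lem}\label{gauss}
Let $L$ be a discrete subgroup of a Euclidean space and $G(x)=\sum_{u\in L}e^{-|u+x|^2}$. Then $G(x)^2G(y)^2\le G(0)^2G(x+y)G(x-y)$.
\end{lem}
\dem
For a coset $\Omega\in L/2L$, let $G_\Omega(z)=\sum_{u\in\Omega}e^{-|u+z|^2/2}$. The map $(u,v)\mapsto(u+v,u-v)$ is a bijection from $L^2$ onto the pairs that are congruent modulo $2L$. By the parallelogram law,
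$$
G(x)G(y)=\sum_\Omega G_\Omega(x+y)G_\Omega(x-y).
$$
In particular $\sum_\Omega G_\Omega(z)^2=G(z)G(0)$. Apply the Cauchy--Schwarz inequality.\eck

Together with Prop.~\ref{mesh}$(a)$, the following theorem proves Th.~\ref{main} in case $(b)$.

\begin{thm}\label{two}
Suppose that $\varphi_E(d)\le Ad^k$ for all $d\ge1$, and let $1\le k<k'<2$. Then $K_q(E)\le Cq^{k'/2}$ for all $q>2$, with $C$ depending only on $A$, $k$ and $k'$.
\end{thm}
\dem
We may suppose that $E$ is finite. For $\theta>0$, let $F(\theta)$ be the supremum of $\log\int\exp(\re f_b)$ over the $b\ge0$ supported by $E$ with $\|b\|_2\le\theta$. Fix such a $b$.

$(a)$ We replace $\exp(\re f_b)$ by a product of theta functions, as in Villain's model. Let $E_1=\{y:0<b_y\le1/2\}$ and $h=\re\sum_{y\in E_1}b_y\e_y$. The other coefficients have sum at most $2\theta^2$, so that $\re f_b\le h+2\theta^2$. Set
$$
\Theta=\prod_{y\in E_1}\ \sum_{n\in\Z}(b_y/2)^{n^2}\e_{ny}.
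$$
For $0<a\le1/4$ and $|z|=1$, the sum $\sum_na^{n^2}z^n$ is positive and its logarithm differs from $2a\re z$ by at most $5a^2$. Hence $|\log\Theta-h|\le2\theta^2$. Let $Z=\int\Theta$, so that $Z\ge1$. Let $c(t)$ be the Fourier coefficients of the density $\nu=\Theta/Z$; they are nonnegative and even in $t$. Put $\lambda^2=\sum_{y\in E_1}c(y)^2$.

As $\int\nu\log\nu\ge0$, we have $\log Z\le\int\nu\log\Theta\le\theta\lambda+2\theta^2$. Therefore
\begin{equation}\label{free}
\log\int\exp(\re f_b)\le\theta\lambda+6\theta^2.
\end{equation}
On the other hand,
\begin{equation}\label{square}
\log\sum_tc(t)^2\le\log\int\Theta^2\le F(2\theta)+4\theta^2.
\end{equation}

$(b)$ We now bound $\lambda$, and may suppose that $E_1\ne\emptyset$. Endow $\R^{E_1}$ with the squared norm $\sum x_y^2\log(2/b_y)$ and let $L=\{n\in\Z^{E_1}:\sum n_yy=0\}$. If $x\in\Z^{E_1}$ and $t=\sum x_yy$, then $c(t)=G(x)/G(0)$. Thus $c$ is positive on the subgroup generated by $E_1$, and on this subgroup Lemma~\ref{gauss} reads
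\begin{equation}\label{super}
\tfrac12\log c(u+t)+\tfrac12\log c(u-t)\ge\log c(u)+\log c(t).
\end{equation}
Let $Y$ be obtained by choosing $y\in E_1$ with probability $c(y)^2/\lambda^2$ and multiplying it by an independent uniform sign. Conditioning on the sign shows that $H(Y)+2\E\log c(Y)\ge2\log\lambda$.

Let $S_j$ be the sum of $j$ independent copies of $Y$. By \eqref{super} and induction, $\E\log c(S_j)\ge j\,\E\log c(Y)$. By Prop.~\ref{walk}, $H(S_j)\ge j(H(Y)-k'\log j-C_0)$. Jensen's inequality now yields
$$
\log\sum_tc(t)^2\ge H(S_j)+2\E\log c(S_j)\ge j(2\log\lambda-k'\log j-C_0).
$$
Let $x=(\lambda^2e^{-C_0-1})^{1/k'}$. If $x\ge1$, the choice $j=\lfloor x\rfloor$ makes the right side at least $x-1$. As $c(0)=1$, we have $x\le1+\log\sum_tc(t)^2$ in all cases. Combining this with \eqref{free} and \eqref{square},
\begin{equation}\label{loop}
F(\theta)\le6\theta^2+C_1\theta\bigl(1+4\theta^2+F(2\theta)\bigr)^{k'/2},
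\end{equation}
where $C_1=e^{(C_0+1)/2}$.

$(c)$ Let $\beta=2/(2-k')$, so that $\beta\ge2$ and $1+\beta k'/2=\beta$. The number $M=\sup_{\theta\ge1}F(\theta)/\theta^\beta$ is finite because $F(\theta)\le\theta(\#E)^{1/2}$. By \eqref{loop},
$$
M\le6+C_1(5+2^\beta M)^{k'/2}.
$$
As $k'<2$, this bounds $M$ in terms of $A$, $k$ and $k'$.

Finally, let $q$ be an even integer and $a\ge0$ with $\|a\|_2=1$; nonnegative coefficients suffice to compute $K_q(E)$. All the integrals $\int f_a^i\overline{f_a}{}^{\,l}$ are nonnegative. Hence, with $\theta=q^{1/\beta}$,
$$
\int|f_a|^q\le2^q\int(\re f_a)^q\le2^qq!\,\theta^{-q}e^{F(\theta)}\le\bigl(2e^Mq^{k'/2}\bigr)^q.
$$
The other values of $q$ follow by monotonicity.\eck

\rem
The bound $k'<2$ enters only in step $(c)$, but it is essential to this method. For products of three independent characters, $F(\theta)$ cannot be bounded independently of $\#E$. The threshold $p=4/3$ also appears, for a different implication, in \cite{lr03}.

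\quest
Does $\kappa(E)=\delta(E)$ hold for every $E\subseteq\Z$? This would show that all $p$-Sidon sets of integers are $\Lambda(q)$ sets.

\quest
By Prop.~\ref{mesh}$(a)$, a set that is $\Lambda(q)$ for all $q$ satisfies $\log\varphi_E(d)=o(d)$. Is this condition sufficient, at least for bounded partial degrees?

\quest
Suppose that a set of matrix entries meets each product of $n$ rows and $n$ columns in $O(n\log^kn)$ entries. Is it a $\sigma(p)$ set in the sense of \cite{hno} for every $p>2$?

\end{document}
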